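\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Ma}{\mathrm{Ma}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Acoustic instability of vortices of the compressible Euler equations at every Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study circular vortices of the two-dimensional isentropic Euler equations. Asymptotics and numerics going back to Broadbent and Moore (1979) predict that vortices which are stable in an incompressible fluid become unstable by emitting sound, however small the Mach number. We prove this prediction. First, every patch of uniform potential vorticity is linearly unstable. Its growing modes of large azimuthal number $m$ are counted by the Morse index of a conserved energy, and a subsonic patch has exactly one for each $m\ge2$. Second, the Rankine vortex has infinitely many growing modes for each $m\ge1$ at every Mach number, and every subsonic vortex with decreasing vorticity and a sharp edge is unstable. For smooth vortices carrying a Kelvin wave we find the growth rate at small Mach number. Third, we pass from linear to nonlinear orbital instability for smooth vortices. As a result, smooth nonlinearly unstable vortices are dense among subsonic vortices with decreasing vorticity.
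\end{abstract}

\section{Introduction}

Consider the isentropic Euler equations in the plane,
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho\bU)=0,\qquad \partial_t\bU+\bU\cdot\nabla\bU+\nabla h=0,\qquad h=\ve^{-2}\int_1^\rho\tau^{\gamma-2}\,d\tau,
\end{equation}
with $\rho\to1$ and $\bU\to0$ at infinity. Here $h$ is the enthalpy for the pressure $\rho^\gamma/(\gamma\ve^2)$, and the sound speed $c$ satisfies
\[
c^2=\ve^{-2}\rho^{\gamma-1}=\ve^{-2}+(\gamma-1)h .
\]
We take $1\le\gamma\le3$, which covers ideal gases and, for $\gamma=2$, shallow water. The system is formally Hamiltonian, and it transports the potential vorticity $Q=\rho^{-1}\curl\bU$.

Let $\zeta(r)\ge0$ be bounded, continuous at $r=0$, zero for $r>R$, and not zero almost everywhere. The \emph{vortex} with vorticity $\zeta$ is the steady solution
\[
\bU_0=r\Omega(r)e_\theta,\qquad \Omega(r)=\frac1{r^2}\int_0^r\zeta(\tau)\tau\,d\tau,\qquad h(r)=-\int_r^\infty\tau\Omega(\tau)^2\,d\tau .
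\]
We always assume that it has no vacuum, that is, $c^2(0)>0$. Its Mach number is $\Ma=\sup r\Omega/c$, and it is \emph{subsonic} if $\Ma<1$. The two standard examples are the \emph{Rankine vortex}, with $\zeta$ constant for $r<R$, and the \emph{patch}, with $Q=\zeta/\rho$ constant for $r<R$. A \emph{growing mode} is a nonzero square integrable solution of the linearized equations that is proportional to $e^{im\theta-i\omega t}$ with $\Im\omega>0$.

For incompressible flow, vortices with nonincreasing $\zeta$ are the basic examples of nonlinear stability \cite{Arnold,MP,GS}. Unstable vortices such as Vishik's \cite{Vishik} are not monotone. The Rankine vortex only carries the neutral waves found by Kelvin \cite{Kelvin}.

Broadbent and Moore \cite{BM} discovered that compressibility changes this picture. Their expansion for small Mach number gives the Kelvin wave $m=2$ the growth rate $\frac{\pi}{32}\Ma^4\,\Omega(0)$, and their computations show instability at finite Mach number. The physical explanation \cite{KL} is that the wave has negative energy, so it grows when sound carries energy away. Further modes of the Rankine vortex were studied by Sozou \cite{Sozou}. Ford \cite{Ford} concluded from a formal WKB analysis for large $m$ that a patch in shallow water, with or without rotation, is always unstable. For smooth vortices, radiation competes with damping at a critical layer \cite{SM}.

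We know of no proof of this instability, linear or nonlinear, at any Mach number. The closest rigorous result known to us is due to Moschidis \cite{Moschidis}, who proved Friedman's ergoregion instability \cite{Friedman}. He obtains unbounded sound waves on a potential vortex around an obstacle. That result needs a supersonic region and does not give exponential growth. We prove the following.

\begin{mainthm}
Let $1\le\gamma\le3$ and $\ve>0$.
\begin{itemize}
\item Every patch has growing modes for all large $m$, and their number is the Morse index of the energy \eqref{E}. A subsonic patch has exactly one growing mode for each $m\ge2$.
\item Every Rankine vortex has infinitely many growing modes for each $m\ge1$. Every subsonic vortex for which $\zeta$ is nonincreasing, Lipschitz on $[0,R)$ and discontinuous at $R$ has a growing mode for each large $m$.
\item Every subsonic vortex with continuous nonincreasing vorticity is a limit, in the $L^\infty$ norm of the vorticity, of nonlinearly orbitally unstable vortices with smooth nonincreasing vorticity.
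\end{itemize}
\end{mainthm}

The precise statements are \textbf{Theorems \ref{T:patch}, \ref{T:rankine}, \ref{T:edge}, \ref{T:nonlinear}} and \textbf{Corollary \ref{C:dense}}. In addition, \textbf{Theorem \ref{T:low}} shows that a fixed smooth monotone vortex with a Kelvin wave is unstable for all small $\ve$, and gives its growth rate.

\begin{remark}
The third statement rules out any stability theorem for \eqref{euler} that rests on monotonicity of the vorticity and smallness of the Mach number alone. It does not assert that every smooth vortex is unstable.
\end{remark}

Our starting point is the method of Lin, Wang and Zeng \cite{LWZ} for traveling waves of the Gross--Pitaevskii equation, later put in abstract form in \cite{LZ}. In their problem the Hessian of the energy has no spectral gap and the symplectic operator has no bounded inverse, so the theory of \cite{GSS} does not apply. They recover the gap in a space that is homogeneous in the phase variable, and they find a negative direction by differentiating the wave. A Pontryagin type argument then gives a growing mode, and the conserved quadratic form controls the rest of the flow.

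Sound waves cause the same difficulties, with the velocity potential in place of the phase. For a patch and a fixed $m$, the energy is a compact perturbation of the square of the homogeneous norm. The translation mode has zero energy for $m=1$, and the same radial profile has negative energy for every $m\ge2$.

The new difficulty is that the modes oscillate in time, so the negative direction could belong to a real frequency $\omega$. A nonzero real frequency is embedded in the acoustic continuum. Its eigenfunction must therefore vanish outside the core, which leaves only the frequency $m\Omega(R)$. We handle this frequency and $\omega=0$ by computing the sign of a second conserved form. The eigenvalue is never expanded in a small parameter, and this is why all Mach numbers can be treated.

If $Q$ varies in the core, the Morse index is infinite. The core and the exterior then still interact through a single boundary value. We replace the index theorem by a scalar version of it, Lemma \ref{L:count}, which is a variant of the Nyquist argument.

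Section 2 sets up the linearized problem. Patches are treated in Section 3 and vortices with decreasing vorticity in Section 4. Section 5 contains the nonlinear results, and Section 6 lists some extensions and remaining questions. Two estimates for the exterior equation are proved in the Appendix.

From now on $\rho,h,c,Q$ refer to the vortex, so that $\rho'=r\rho\Omega^2/c^2$ and $\zeta=2\Omega+r\Omega'$. For radial profiles, $L^2$ means $L^2(r\,dr)$. We write $[f]=f(R+)-f(R-)$ and $H^\infty=\bigcap_kH^k(\R^2)$. The letter $C$ denotes positive constants, which are independent of $m$ when $m$ is large.

\section{The linearized equation around a vortex}

\subsection{The linearized operator}

For $m\in\mathbf Z$, let $\mathcal H_m$ be the space of perturbations of enthalpy and velocity
\[
z=(\eta,\bu)=e^{im\theta}\big(\eta(r),\,u(r)e_r+v(r)e_\theta\big),\qquad
\|z\|^2=\int_0^\infty\rho\Big(\frac{|\eta|^2}{c^2}+|u|^2+|v|^2\Big)r\,dr<\infty .
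\]
The linearized equation is $i\partial_tz=A_mz$, where
\begin{equation}\label{A}
A_m(\eta,u,v)=m\Omega\,(\eta,u,v)-i\Big(\frac{c^2}{\rho}\dv(\rho\bu),\ \eta'-2\Omega v,\ \frac{im}{r}\eta+\zeta u\Big).
\end{equation}
The domain is $D_m=\{z\in\mathcal H_m:\nabla\eta,\ \dv\bu\in L^2(\R^2)\}$. Growing modes are the eigenvectors of $A_m$ with $\Im\omega>0$. We count them with algebraic multiplicity.

\begin{lemma}\label{L:fredholm}
The operator $-iA_m$ generates a strongly continuous group. The nonreal spectrum of $A_m$ consists of isolated eigenvalues of finite multiplicity, and they satisfy $|\Im\omega|\le\|r\Omega'\|_\infty$.
\end{lemma}

\begin{proof}
Write $A_m=S+K$ with $Kz=(0,0,-ir\Omega'u)$. The operator $S$ is the self-adjoint acoustic operator plus bounded Hermitian terms, and $\|K\|\le\|r\Omega'\|_\infty$. Since $(ru)'=r\dv\bu-imv$, the graph norm of $S$ controls $u$ in $H^1$ of each compact subinterval of $(0,\infty)$. Moreover $r\Omega'\to0$ as $r\to0$ and as $r\to\infty$. Hence $K$ is $S$-compact, and the analytic Fredholm theorem applies in each half-plane.
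\end{proof}

\subsection{The radial equations}

Let $m\ge1$ and put
\[
\eta=iG,\qquad v=\frac{im}{r}\phi,\qquad F=r\rho u,\qquad \sigma=\omega-m\Omega(r).
\]
For $z\in D_m$, the functions $F$ and $G$ are locally absolutely continuous on $(0,\infty)$. The equation $A_mz=\omega z$ reads
\begin{equation}\label{GF}
G=\sigma\phi+\frac QmF,\qquad G'=\frac{\sigma F}{r\rho}+\frac{2m\Omega}{r}\phi,\qquad F'=\frac{m^2\rho}{r}\phi-\frac{r\rho\sigma}{c^2}G .
\end{equation}
Where $Q$ is Lipschitz and $\sigma\ne0$, we can eliminate $G$ and obtain the equivalent system
\begin{equation}\label{ODE}
\phi'=b\phi+\Big(a_1-\frac{Q'}{m\sigma}\Big)F,\qquad F'=a_2\phi-bF,
\end{equation}
where
\[
a_1=\frac1{r\rho}+\frac{r\rho Q^2}{m^2c^2},\qquad a_2=\frac{m^2\rho}{r}-\frac{r\rho\sigma^2}{c^2},\qquad b=\frac{r\rho Q\sigma}{mc^2}.
\]
Its solutions satisfy
\begin{equation}\label{flux}
\Im(\phi\bar F)'=\Im\omega\,\Big(\frac{2r\rho}{c^2}\Re(G\bar\phi)+\frac{Q'}{m|\sigma|^2}|F|^2\Big).
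\end{equation}
Suppose $Q$ is Lipschitz on $[0,R)$ and $\sigma\neq0$ on $[0,R]$. The usual Volterra iteration at the origin gives a unique \emph{regular solution} $(\phi,F)=r^m(1,m\rho(0))+O(r^{m+1})$. It is holomorphic in $\omega$ and real for real $\omega$.

For $r>R$ we have $Q=0$, $\Omega=\Omega(R)R^2/r^2$, and $c^2=\ve^{-2}(1-\kappa R^2/r^2)$ with $0\le\kappa<1$. Thus $F=r\rho\phi'$, and $y=\sqrt{r\rho}\,\phi$ solves
\begin{equation}\label{ext}
y''=Py,\qquad P=\frac{m^2}{r^2}-\frac{\sigma^2}{c^2}+\frac{(\sqrt{r\rho})''}{\sqrt{r\rho}}=-\ve^2\omega^2+O(r^{-2}).
\end{equation}
This is a Schr\"odinger equation with an integrable potential. For real $\omega\ne0$ it has no nonzero solution in $L^2(dr)$. For $\Im\omega\ge0$ and $\omega\ne0$ it has a Jost solution $y\sim e^{i\ve\omega r}$, which is holomorphic in $\omega$ for $\Im\omega>0$ and continuous up to the real axis. Let $\phi_+$ be the corresponding function $\phi$, and set
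\[
Z(\omega)=R\phi_+'(R)/\phi_+(R).
\]
For real $\omega$, the quantity $\Im(y'\bar y)=\ve\omega$ is constant in $r$. Therefore
\begin{equation}\label{ImZ}
\phi_+(R)\ne0\quad\text{and}\quad\Im Z(\omega)>0\qquad\text{for }\omega>0 .
\end{equation}
When $\Im\omega>0$, a nonzero solution of \eqref{GF} on $(0,R)$ of size $O(r^m)$ extends to a growing mode provided that
\begin{equation}\label{match}
F(R)=\rho(R)Z(\omega)\,\phi(R+),\qquad\text{where}\quad\phi(R+)=\frac{G(R)}{\sigma(R)}=\phi(R-)+\frac{Q(R-)F(R)}{m\sigma(R)} .
\end{equation}

\section{Instability of vortex patches}

In this section $Q=Q_0>0$ for $r<R$. Then
\begin{equation}\label{Om}
\Omega(r)=Q_0\int_0^1\rho(r\tau)\tau\,d\tau\qquad(r\le R),
\end{equation}
so $\Omega$ is strictly increasing in the core.

Patches are obtained by integrating \eqref{Om} and $h'=r\Omega^2$ from the origin, switching to potential flow at $R$, and rescaling the density. All Mach numbers occur as $R$ varies. Indeed, suppose $r\rho'/\rho=(r\Omega/c)^2$ stayed bounded along the interior solution. That solution would be global with $\Omega\ge\rho/C$, and $\gamma\le3$ would give $r\Omega/c\ge r/C$, a contradiction.

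\subsection{Energy and angular momentum}

For a solution of the linearized equation, the distribution $q=\curl\bu-\zeta\eta/c^2$ satisfies $(\partial_t+im\Omega)q=-\rho Q'u$. The right side vanishes for $r\ne R$. Hence the closed subspace
\[
X_m=\Big\{z\in\mathcal H_m:\ u=\phi'-\frac{r\zeta}{mc^2}G\ \text{ on }(0,R)\cup(R,\infty)\Big\},
\]
on which $q=0$ for $r\neq R$, is invariant. It contains all generalized eigenvectors with nonreal eigenvalue.

The elements of $X_m$ are the pairs $(\phi,G)$ with $G,\ \phi/r,\ \phi'\in L^2$, where $\phi$ may jump at $R$. As in \cite{LWZ}, we do not require $\phi\in L^2$. For $z\in D_m\cap X_m$, the components of $A_mz$ are
\begin{equation}\label{Az}
\phi_1=m\Omega\phi+G-\frac QmF,\qquad G_1=m\Omega G+\frac{c^2}{r\rho}\Big(\frac{m^2\rho}{r}\phi-F'\Big).
\end{equation}
In particular $\phi_1\in L^2$ and $[\phi_1]=m\Omega(R)[\phi]+Q_0F(R)/m$.

Define the Hermitian forms
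\begin{align}
E_m(z)&=\|z\|^2+2m\int_0^\infty\frac{\rho\Omega}{c^2}\Re(G\bar\phi)\,r\,dr-\frac{m^2\Omega(R)}{Q_0}\big|[\phi]\big|^2,\label{E}\\
J_m(z)&=2\int_0^\infty\frac{\rho}{c^2}\Re(G\bar\phi)\,r\,dr-\frac m{Q_0}\big|[\phi]\big|^2.\label{J}
\end{align}
They are the patch versions of the pseudo-energy and pseudo-momentum of Ripa \cite{Ripa}. The form $E_m$ is bounded on $X_m$, while $J_m$ requires some decay. We use the same letters for the sesquilinear forms.

\begin{lemma}\label{L:EJ}
If $z\in D_m\cap X_m$, $\tilde z\in X_m$ and $\tilde\phi\in L^2$, then
\begin{equation}\label{EJ}
E_m(z,\tilde z)=J_m(A_mz,\tilde z).
\end{equation}
Consequently the linearized flow on $X_m$ preserves $E_m$.
\end{lemma}

\begin{proof}
Insert \eqref{Az} into \eqref{J} and integrate by parts:
\[
-\int_0^\infty F'\bar{\tilde\phi}\,dr=\int_0^\infty F\bar{\tilde\phi}'\,dr+F(R)\overline{[\tilde\phi]}.
\]
There are no terms at $0$ or $\infty$, because $\int|F\tilde\phi|\,dr/r<\infty$. The last term cancels the contribution of $Q_0F(R)/m$ to $[\phi_1]$. The remaining terms containing $F$ add up to $\int F\bar{\tilde u}\,dr$, by the definition of $X_m$. This proves \eqref{EJ}.

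Since $\phi_1\in L^2$, for $z,\tilde z\in D_m\cap X_m$ we get
\[
E_m(z,A_m\tilde z)=J_m(A_mz,A_m\tilde z)=E_m(A_mz,\tilde z).
\]
Thus $E_m$ is conserved.
\end{proof}

\subsection{Spectral properties of the energy}

\begin{proposition}\label{P:E}
Let $m\ge2$. There is an $E_m$-orthogonal decomposition $X_m=X^-\oplus N\oplus X^+$ with the following properties.
\begin{enumerate}
\item[(i)] $E_m$ is negative definite on $X^-$, zero on $N$, and uniformly positive on $X^+$.
\item[(ii)] $N=\ker A_m\cap X_m$ is finite dimensional, and $n_m:=\dim X^-$ satisfies $1\le n_m<\infty$.
\item[(iii)] If the patch is subsonic, then $n_m=1$ and $N=\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For every $m\ge1$, the norm of $X_m$ controls $\phi$ in $H^1_{loc}$ up to each side of $R$. Also $r\Omega\to0$ at $0$ and at $\infty$. So the map $z\mapsto\Omega\phi=r\Omega\cdot\phi/r$ is compact into $L^2$, and $z\mapsto[\phi]$ is bounded. Hence $E_m$ is represented by the identity plus a compact self-adjoint operator. This gives (i), with $X^-$ and $N=\ker E_m$ finite dimensional.

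The space $N$ is invariant under the flow and finite dimensional, so it lies in $D_m$. Testing \eqref{EJ} with smooth compactly supported pairs $(\tilde\phi,\tilde G)$ shows that $A_m=0$ on $N$. Conversely, \eqref{EJ} shows that $\ker A_m\cap X_m\subset N$, since the elements with $\tilde\phi\in L^2$ are dense.

To find a negative direction, let $z^{(m)}\in X_m$ be given by
\[
\phi=\frac rm(r\Omega)',\qquad G=r\Omega^2,\qquad\text{so that}\quad u=\frac\Omega m .
\]
For $m=1$ this is the translation mode $i(\partial_{x_1}+i\partial_{x_2})(h,\bU_0)$. It solves \eqref{GF} with $\omega=0$, so $E_1(z^{(1)})=0$. The only term of $E_m(z^{(m)})$ that depends on $m$ is the one containing $u$. Therefore
\[
E_m(z^{(m)})=-\Big(1-\frac1{m^2}\Big)\int_0^\infty\rho\,\Omega^2\,r\,dr<0\qquad(m\ge2).
\]

Finally, if $r\Omega<c$ everywhere, then
\[
\frac{|G|^2}{c^2}+\frac{2m\Omega}{c^2}\Re(G\bar\phi)+\frac{m^2}{r^2}|\phi|^2
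\]
is pointwise positive definite. So $E_m>0$ on the hyperplane $[\phi]=0$, and $n_m+\dim N\le1$.
\end{proof}

\subsection{Linear instability and exponential trichotomy}

\begin{theorem}\label{T:patch}
(a) For every patch there is $m_0\ge2$ such that for each $m\ge m_0$ there are exactly $n_m\ge1$ growing modes.

(b) If the patch is subsonic, then for every $m\ge2$ there is exactly one growing mode $z_u$. If $\omega$ is its frequency, there is an invariant splitting
\[
X_m=\operatorname{span}\{z_u\}\oplus\operatorname{span}\{z_s\}\oplus X^c,\qquad A_mz_s=\bar\omega z_s,
\]
and the flow on $X^c$ is bounded uniformly in $t\in\R$.
\end{theorem}

We use Pontryagin's theorem \cite{Pontryagin} in the following form (see also \cite{LZ}). A self-adjoint operator in a Pontryagin space with $n$ negative squares has an invariant nonpositive subspace of dimension $n$, contained in its domain, on which all eigenvalues have $\Im\omega\ge0$. We also need the next lemma, whose proof follows that of the theorem.

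\begin{lemma}\label{L:real}
Assume that $m$ is large, or that the patch is subsonic and $m\ge2$. Let $0\ne z\in D_m\cap X_m$ satisfy $A_mz=\omega z$ with $\omega\in\R$. If $\omega\ne0$, then $E_m(z)>0$. If $\omega=0$, then $J_m(z)<0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:patch}]
Generalized eigenvectors with $\Im\omega>0$ decay as $t\to-\infty$. So the conserved form $E_m$ vanishes identically on their span. This span meets $N$ only at $0$, and hence has dimension at most $n_m$.

For the converse, note that $X_m/N$ with the form $E_m$ is a Pontryagin space with $n_m$ negative squares. The flow induces on it a strongly continuous group preserving $E_m$. The operator induced by $A_m$ is therefore self-adjoint. Let $W$ be the subspace given by Pontryagin's theorem.

Suppose that $W$ contains an eigenvector with a real eigenvalue $\omega$. Lift it to $z\in D_m\cap X_m$. Then
\[
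z\notin N,\qquad (A_m-\omega)z=z_0\in N,\qquad E_m(z)\le0 .
\]
If $\omega\ne0$, then $z+z_0/\omega$ is an eigenvector with nonpositive energy, contrary to Lemma \ref{L:real}. If $\omega=0$, then $z_0=A_mz\ne0$ by Proposition \ref{P:E}(ii), and $\phi_0\in L^2$. By \eqref{EJ},
\[
J_m(z_0)=J_m(A_mz,z_0)=E_m(z,z_0)=0,
\]
again contrary to Lemma \ref{L:real}. So all $n_m$ eigenvalues on $W$ have $\Im\omega>0$. The preimage of $W$ is a finite dimensional invariant subspace of $A_m$, and it contains $n_m$ growing modes.

It remains to prove the splitting in (b). The coefficients in \eqref{Az} are real, so conjugating the pair $(\phi,G)$ of $z_u$ gives $z_s$. Both vectors have zero energy. Hence $E_m(z_u,z_s)\ne0$, because $n_m=1$ and $N=\{0\}$. Their $E_m$-orthogonal complement $X^c$ is invariant, and $E_m$ is positive definite on it. Since $E_m$ is the identity plus a compact form, it is equivalent to $\|z\|^2$ on $X^c$. Its conservation gives the uniform bound.
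\end{proof}

\begin{proof}[Proof of Lemma \ref{L:real}]
By the definition of $X_m$, system \eqref{ODE} holds with $Q'=0$ on each side of $R$, even at zeros of $\sigma$. Its coefficients are real, so
\begin{equation}\label{real}
(\phi\bar F)'=a_1|F|^2+a_2|\phi|^2\qquad(r\ne R).
\end{equation}
We will also use the inequality
\begin{equation}\label{AMGM}
a_1|F|^2+\frac{m^2\rho}{r}|\phi|^2\ge\frac{2m}{R}|F\phi|\qquad(r<R).
\end{equation}

\textbf{Case 1: $\omega\ne0$.} Since $G=\sigma\phi$ is in $L^2$ for $r>R$, the solution $y$ of \eqref{ext} is square integrable. So $z=0$ for $r>R$, and $F(R)=G(R)=0$. Hence $\sigma(R)\phi(R-)=0$. As $z\ne0$, we have $\phi(R-)\ne0$ and thus
\[
\omega=m\Omega(R),\qquad 0\le\sigma\le m\Omega(R)\quad\text{in the core}.
\]
Normalize $\phi(R-)=1$, so that $\phi$ and $F$ are real. Integrating \eqref{real} gives
\begin{equation}\label{core}
\int_0^R\big(a_1F^2+a_2\phi^2\big)\,dr=0 .
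\end{equation}

If the patch is subsonic, then $r\rho'/\rho<1$, so $\rho(r)\ge\frac rR\rho(R)$ in the core. Since $\gamma\le3$, we get $c(r)\ge\frac rRc(R)>r\Omega(R)$. Thus $a_2>0$, and \eqref{core} is impossible.

Now let the patch be arbitrary and $m$ large. Put $I=\int_0^Rr\rho c^{-2}\sigma\phi^2\,dr$. By \eqref{core}, \eqref{AMGM} and $\sigma\le Cm$, we have $\int_0^R|F\phi|\,dr\le CI$. Therefore
\begin{equation}\label{Jlow}
J_m(z)=2I+\frac{2Q_0}{m}\int_0^R\frac{r\rho}{c^2}F\phi\,dr-\frac m{Q_0}\ \ge\ \Big(2-\frac Cm\Big)I-\frac m{Q_0}.
\end{equation}
Choose $\delta>0$, independent of $m$, such that $r\sigma\le mc/2$ on $[R-\delta,R]$. On this interval $a_1\ge1/C$, $a_2\ge m^2/C$ and $|b|\le C$. With $B(r)=\int_r^Rb$,
\[
(e^B\phi)'=e^{2B}a_1\,(e^{-B}F),\qquad (e^{-B}F)'=e^{-2B}a_2\,(e^B\phi).
\]
Starting from $\phi(R-)=1$ and $F(R)=0$, comparison gives $e^B\phi\ge\cosh(m(R-r)/C)$ on $[R-\delta,R)$. Since $\sigma\ge m/C$ on $[R-\delta,R-\delta/2]$, we obtain $I\ge C^{-1}e^{m/C}$. By \eqref{Jlow}, $J_m(z)>0$ for large $m$. Then $E_m(z)=\omega J_m(z)>0$ by \eqref{EJ}.

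\textbf{Case 2: $\omega=0$.} By Proposition \ref{P:E}(iii), this does not occur for a subsonic patch. In general $\sigma=-m\Omega<0$ and $F(R)=m\sigma(R)[\phi]/Q_0$. Put
\[
I=\int_0^\infty\frac{r\rho}{c^2}|\sigma||\phi|^2\,dr+\frac m{Q_0}\big|[\phi]\big|^2>0 .
\]
Integrating \eqref{real} over both sides of $R$, we find
\[
\int_0^\infty\Big(a_1|F|^2+\frac{m^2\rho}{r}|\phi|^2\Big)dr=\int_0^\infty\frac{r\rho}{c^2}\sigma^2|\phi|^2\,dr+\frac{m|\sigma(R)|}{Q_0}\big|[\phi]\big|^2\le CmI .
\]
By \eqref{AMGM}, $\int_0^R|F\phi|\,dr\le CI$. Hence $J_m(z)\le-I+CI/m<0$ for large $m$.
\end{proof}

\section{Instability of vortices with decreasing vorticity}

We now solve \eqref{match} by means of the next lemma. In each application, the sign condition on $f\bar g$ says that the waves of the core have negative energy. The sign condition on $w$ says that sound carries positive energy away.

\begin{lemma}\label{L:count}
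Let $\mathcal O$ be a disc or an annulus centered on the real axis, and let $\mathcal O^+=\mathcal O\cap\{\Im\lambda>0\}$. Let $f,g$ be holomorphic near $\overline{\mathcal O}$, real on the real axis, and without common zeros. Assume that $\Im(f\bar g)$ has the sign of $\Im\lambda$.

Let $w$ be holomorphic in $\mathcal O^+$ and continuous on its closure. Assume that $\Im w>0$ at real points, and that $|wg|<|f|$ on the arcs bounding $\mathcal O^+$. Then $f-wg$ has as many zeros in $\mathcal O^+$ as $f$ has in $\mathcal O$.
\end{lemma}

\begin{proof}
Choose $\tau>0$ with $\tau|g|<|f|$ on $\partial\mathcal O$, and put $w_t=(1-t)w+it\tau$ for $0\le t\le1$. The function $f-w_tg$ has no zero on the arcs, where $|w_tg|<|f|$. It has no real zero, since $\Im w_t>0$ there. So its number of zeros in $\mathcal O^+$ does not depend on $t$.

By Rouch\'e's theorem, $f-i\tau g$ has as many zeros in $\mathcal O$ as $f$. At each of them $\Im(f\bar g)=\tau|g|^2>0$, so they all lie in $\mathcal O^+$.
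\end{proof}

When $\mathcal O$ is a disc and $g=1$, the sign condition on $f\bar g$ follows from $\Re f'>0$.

\subsection{The Rankine vortex}

\begin{theorem}\label{T:rankine}
Let $\zeta=2\Omega_0$ for $r<R$. For every $m\ge1$ there are infinitely many growing modes, with frequencies converging to $m\Omega_0$.
\end{theorem}

\begin{proof}
In the core, $\sigma=\omega-m\Omega_0$ is constant. For small $\sigma\ne0$, system \eqref{GF} gives
\[
F=\frac{\rho\,(\sigma rG'-2m\Omega_0G)}{\sigma^2-4\Omega_0^2}
\]
and reduces to the Sturm--Liouville equation
\begin{equation}\label{SL}
-(r\rho G')'+\frac{m^2\rho}{r}G=\lambda\frac{r\rho}{c^2}G,\qquad\lambda=\sigma^2-4\Omega_0^2-\frac{2m\Omega_0^3}{\sigma}.
\end{equation}
The map $\sigma\mapsto\lambda$ is conformal from a punctured neighborhood of $0$ onto a neighborhood of $\infty$. It preserves the real axis and the upper half-plane.

Let $G(r;\lambda)\sim r^m$ be the regular solution of \eqref{SL}, and put $f(\lambda)=G(R;\lambda)$ and $g(\lambda)=RG'(R;\lambda)$. These functions are entire, real on the real axis, and have no common zeros. Multiplying \eqref{SL} by $\bar G$ gives
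\[
\rho(R)\Im(f\bar g)=\Im\lambda\int_0^R\frac{r\rho}{c^2}|G|^2\,dr .
\]
Condition \eqref{match} becomes $f=wg$, where
\[
w=\frac{\sigma^2}{2m\Omega_0\sigma+(\sigma^2-4\Omega_0^2)Z(\omega)} .
\]
By \eqref{ImZ}, for large $|\lambda|$ with $\Im\lambda\ge0$ we have $|w|\le C|\lambda|^{-2}$, and $\Im w>0$ if $\lambda$ is real. In this proof $m$ is fixed and $C$ may depend on it.

The zeros of $f$ are the eigenvalues $0<\lambda_1<\lambda_2<\cdots$ of the Dirichlet operator $L$ of \eqref{SL}, which is self-adjoint in $L^2(r\rho c^{-2}dr)$. Put $G_\lambda=G(\cdot\,;\lambda)/f(\lambda)$. Then $G_\lambda=G_0+\lambda(L-\lambda)^{-1}G_0$, and Green's identity gives
\[
\rho(R)\Big(\frac gf(\lambda)-\frac gf(0)\Big)=-\lambda\,\langle G_\lambda,G_0\rangle .
\]
Hence, for large $|\lambda|$,
\begin{equation}\label{wg}
\Big|\frac{wg}{f}\Big|\le\frac C{|\lambda|}+\frac{C}{\inf_j|\lambda-\lambda_j|}.
\end{equation}

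Comparison with the Bessel operator gives $\lambda_j\ge j^2/C$, so the gaps between consecutive eigenvalues are unbounded. Let $\ell_1<\ell_2<\cdots$ be the midpoints of a sequence of gaps whose lengths tend to infinity. For large $k$, the right side of \eqref{wg} is less than $1$ on the circle $|\lambda|=\ell_k$. Each annulus $\ell_k<|\lambda|<\ell_{k+1}$ contains some $\lambda_j$. By Lemma \ref{L:count}, its upper half contains a solution of $f=wg$, which gives a growing mode.
\end{proof}

\subsection{Vortices with a sharp edge}

\begin{theorem}\label{T:edge}
Let $\zeta$ be nonincreasing and Lipschitz on $[0,R)$, with $\zeta_-=\zeta(R-)>0$. Assume that
\begin{equation}\label{relsub}
r\big(\Omega(r)-\Omega(R)\big)<c(r)\qquad(0\le r\le R).
\end{equation}
Then for every large $m$ there is a growing mode with $\omega=m\Omega(R)-\frac12\zeta_-+O(1/m)$.
\end{theorem}

Condition \eqref{relsub} holds for every subsonic vortex, and for the Rankine vortex at every Mach number. The exterior estimate that we need is proved in Appendix 1.

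\begin{lemma}\label{L:largem}
As $m\to\infty$, $Z(m\Omega(R)+s)=-m+O(1)$, uniformly for $s$ in bounded subsets of $\{\Im s\ge0\}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:edge}]
Let $\omega=m\Omega(R)+s$ with $|s+\zeta_-/2|\le\zeta_-/3$. Since $\Omega$ is nonincreasing, $\zeta_-/6\le|\sigma|\le Cm$ in the core. For the regular solution put $Y=m\rho\phi/F$, so that $Y(0+)=1$. By \eqref{ODE},
\[
rY'=m(1-\alpha^2Y^2)+O(1+|Y|^2),\qquad\alpha^2=1-\frac{r^2(\Omega-\Omega(R))^2}{c^2}.
\]
By \eqref{relsub}, $\alpha$ is positive and Lipschitz on $[0,R]$, and $\alpha(0)=\alpha(R)=1$. As long as $e=\alpha Y-1$ satisfies $|e|\le1/2$, we have
\[
re'=-m\alpha\,e(2+e)+O(1).
\]
So $|e|\le C/m$ throughout the core, and $Y(R-)=1+O(1/m)$.

Condition \eqref{match} is the equation $f=w$, where
\[
f(s)=-1-Y(R-)-\frac{\zeta_-}{s},\qquad w(s)=-1-\frac mZ .
\]
The function $f$ is holomorphic, real for real $s$, and equal to $-2-\zeta_-/s+O(1/m)$. Let $\mathcal O$ be the disc $|s+\zeta_-/2|<\zeta_-/4$. For large $m$, Cauchy's estimates give $\Re f'>0$ on $\overline{\mathcal O}$. Also $f$ has one zero in $\mathcal O$, and $|f|\ge1/C$ on $\partial\mathcal O$.

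By Lemma \ref{L:largem}, $w=O(1/m)$. By \eqref{ImZ}, $\Im w>0$ for real $s$. Lemma \ref{L:count} with $g=1$ gives a solution in $\mathcal O^+$, and it satisfies $2+\zeta_-/s=O(1/m)$.
\end{proof}

\subsection{Smooth vortices at small Mach number}

Fix a nonincreasing $\zeta\in C_0^\infty(\R^2)$ and $m\ge2$. In the limit $\ve=0$, system \eqref{ODE} becomes $\phi=rF'/m^2$ together with Rayleigh's equation
\begin{equation}\label{ray}
(rF')'=\frac{m^2}{r}F-\frac{m\zeta'}{\omega-m\Omega}F .
\end{equation}
A \emph{Kelvin wave} is a nonzero solution $F_0$ of \eqref{ray} that vanishes at $0$ and $\infty$ and has a frequency $\omega_0\in(0,m\Omega(R))$. We normalize $F_0(R)=1$.

\begin{remark}\label{R:kelvin}
Kelvin waves exist whenever the form
\[
\int_0^\infty\Big(r|F'|^2+\frac{m^2}{r}|F|^2-\frac{|\zeta'|}{\Omega-\omega/m}|F|^2\Big)dr
\]
takes a negative value for some $\omega\in(0,m\Omega(R))$. Indeed, at $\omega=0$ the form is coercive, because $r\Omega>0$ solves \eqref{ray} with $m=1$ and $\omega=0$. Its last term is compact and continuous in $\omega$, so the form has a kernel at an intermediate frequency.

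For example, let $\zeta$ be constant on $[0,R-\delta]$ with $\delta$ small. The test function $F=\min(r/R,R/r)^m$ and the value $\omega=m(1-\delta)\Omega(R)$ make the last term of size $1/\delta$, so the criterion is met.
\end{remark}

\begin{theorem}\label{T:low}
Suppose that $\zeta$ has a Kelvin wave $(F_0,\omega_0)$. Then for all small $\ve>0$ the vortex has a growing mode with frequency $\omega_\ve\to\omega_0$, and
\begin{equation}\label{rate}
\Im\omega_\ve=\frac{2\pi+o(1)}{m!\,(m-1)!\,I_0}\Big(\frac{\ve\omega_0R}{2}\Big)^{2m},\qquad I_0=\int_0^R\frac{|\zeta'|F_0^2}{(\omega_0-m\Omega)^2}\,dr .
\end{equation}
\end{theorem}

Inserting the Rankine values $m=2$, $\omega_0=\Omega_0$ and $I_0=2/\Omega_0$ into \eqref{rate} gives the rate found in \cite{BM}. The proof uses the following lemma from Appendix 2, where $H=H_m^{(1)}$ is the Hankel function.

\begin{lemma}\label{L:hankel}
Let $k=\ve\omega$, with $\omega$ in a compact subset of $\{\Re\omega>0,\ \Im\omega\ge0\}$. After multiplying $\phi_+$ by a constant, we have as $\ve\to0$, uniformly in $\omega$ and in $R\le r\le1/\ve$,
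\[
\phi_+=H(kr)+o(1)|H(kr)|,\qquad r\phi_+'=krH'(kr)+o(1)|H(kr)| .
\]
In particular, $Z(\omega)\to-m$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:low}]
For the regular solution put $T_\ve(\omega)=F(R)/(\rho(R)\phi(R))$. Near $\omega_0$ this function is holomorphic and real on the real axis, and it converges uniformly to $T_0$. The Kelvin wave has $\phi(R)=-1/m$, so $T_0(\omega_0)=-m$. Integrating \eqref{flux} over $(0,R)$ with $\ve=0$ gives
\[
T_0'(\omega_0)=mI_0>0 .
\]
Apply Lemma \ref{L:count} on a small disc around $\omega_0$, with $f=T_\ve+m$, $g=1$ and $w=Z+m$. Its hypotheses hold for small $\ve$, by \eqref{ImZ} and Lemma \ref{L:hankel}. We obtain a solution $\omega_\ve\to\omega_0$ of \eqref{match} with $\Im\omega_\ve>0$.

Normalize this mode by $F(R)=1$ and integrate \eqref{flux} over $(0,1/\ve)$. By Lemma \ref{L:hankel}, $|\phi|\le Cr^{-m}$ on $[R,1/\ve]$. So the term containing $c^{-2}$ contributes $O(\ve^2)$ to the integral, and
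\[
\Im(\phi\bar F)(1/\ve)=\Big(-\frac{I_0}{m}+o(1)\Big)\Im\omega_\ve .
\]
On the other hand, $\Im\big(xH'(x)\overline{H(x)}\big)=2/\pi$ for $x>0$. By Lemma \ref{L:hankel}, the left side therefore equals
\[
-\Big(\frac2\pi+o(1)\Big)m^{-2}\,|H(\ve\omega_\ve R)|^{-2}.
\]
Since $|H(x)|\sim\pi^{-1}(m-1)!\,|2/x|^m$ as $x\to0$, formula \eqref{rate} follows.
\end{proof}

\section{Nonlinear instability of smooth vortices}

\subsection{From growing modes to orbital instability}

\begin{theorem}\label{T:nonlinear}
Let $\zeta\in C_0^\infty(\R^2)$, and suppose that the vortex has a growing mode with $m\ge2$. Then there is $\beta>0$ with the following property. For each integer $\ell\ge4$, system \eqref{euler} has a classical solution $(h+\eta,\bU_0+\bu)$ on $t\le0$, with nonnegative vorticity, such that
\[
\|(\eta,\bu)(t)\|_{H^\ell}\le Ce^{\beta t},\qquad
\theta_0:=\inf_{x_0\in\R^2}\big\|\curl(\bU_0+\bu(0))-\zeta(\cdot-x_0)\big\|_{L^2}>0 .
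\]
\end{theorem}

Taking the value at a large negative time as initial data gives \emph{nonlinear orbital instability}. A perturbation of size $\delta$ in $H^\ell$ moves the vorticity a fixed distance $\theta_0$ from all translates of $\zeta$, within time $O(|\log\delta|)$. The proof uses approximate solutions of high order, following Grenier \cite{Grenier}.

\begin{proof}
\textbf{Step 1. Regularity.} Suppose that $\omega\notin\R$, $z\in D_n$ and $(A_n-\omega)z\in H^\infty$. We claim that $z\in H^\infty$. On $\mathcal H_n$ the operator $\bU_0\cdot\nabla=\Omega\partial_\theta$ has order zero. So if $z\in H^k$, the equation gives $\nabla\eta,\ \dv\bu\in H^k$. Taking the curl gives
\begin{equation}\label{curl}
-i(\omega-n\Omega)\curl\bu+\dv(\zeta\bu)\in H^\infty .
\end{equation}
Since $(\omega-n\Omega)^{-1}$ has bounded derivatives of all orders, $\curl\bu\in H^k$. Thus $z\in H^{k+1}$, and the claim follows by induction.

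\textbf{Step 2. Choice of the mode.} For an eigenvector of $A_0$ with $\omega\ne0$, eliminating $\eta$ and $v$ gives
\[
\omega^2\int\rho|u|^2=\int2\Omega\zeta\rho|u|^2+\int\frac{c^2}{\rho}|\dv(\rho\bu)|^2 .
\]
So $A_0$ has real spectrum. The spectrum of $A_{-n}$ is obtained from that of $A_n$ by $\omega\mapsto-\bar\omega$.

Let $\Lambda$ be the supremum of $\Im\omega$ over the spectra of all $A_n$ with $n\in m\mathbf Z$. By Lemma \ref{L:fredholm}, $0<\Lambda<\infty$. Choose a positive multiple $n$ of $m$ and an eigenvector $z_{10}$ of $A_n$ whose eigenvalue satisfies $\beta:=\Im\omega>\Lambda/2$.

The vorticity of $z_{10}$ is not identically zero. Otherwise its velocity $\bu$ is a gradient, and $\dv(\zeta\bu)=0$ because the expression in \eqref{curl} vanishes. Then $\int\zeta|\bu|^2=0$. So $\phi=F=0$ on an interval, and $z_{10}=0$ by \eqref{ODE}.

\textbf{Step 3. Approximate solutions.} Since $c^2$ is affine in $h$, the perturbation $z=(\eta,\bu)$ solves exactly
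\[
\partial_tz=-iAz+\mathcal B(z,z),\qquad
\mathcal B(z,\tilde z)=-\big(\bu\cdot\nabla\tilde\eta+(\gamma-1)\eta\dv\tilde\bu,\ \bu\cdot\nabla\tilde\bu\big),
\]
where $A$ acts as $A_k$ on $\mathcal H_k$. Put $z_{01}=\overline{z_{10}}$ and $\omega_{jk}=j\omega-k\bar\omega$. For $j+k\ge2$, define $z_{jk}\in\mathcal H_{(j-k)n}$ recursively by
\[
(A_{(j-k)n}-\omega_{jk})z_{jk}=-i\sum_{0<j'+k'<j+k}\mathcal B(z_{j'k'},z_{j-j',k-k'}),
\]
where $0\le j'\le j$ and $0\le k'\le k$. This is possible because $\Im\omega_{jk}\ge2\beta>\Lambda$. By Step 1, $z_{jk}\in H^\infty$. The real function
\[
z^M=\sum_{1\le j+k\le M}e^{-i\omega_{jk}t}z_{jk}
\]
solves the equation for $t\le0$ up to an error $O(e^{(M+1)\beta t})$ in every $H^k$.

\textbf{Step 4. An exact solution.} In the variables $(h,\bU)$, system \eqref{euler} is symmetric hyperbolic with symmetrizer $\operatorname{diag}(c^{-2},1,1)$. The vortex and all its derivatives are bounded. We use the standard local existence theorem and energy estimate \cite{Majda}.

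Let $z$ solve the equation with $z(-T)=z^M(-T)$, and put $w=z-z^M$. There are $\delta_0,C_*>0$, depending only on the vortex and $\ell$, such that while $\|z^M\|_{H^{\ell+1}}+\|w\|_{H^\ell}\le\delta_0$,
\[
\frac d{dt}|w|_\ell\le C_*|w|_\ell+C_Me^{(M+1)\beta t}.
\]
Here $|w|_\ell$ is the equivalent $H^\ell$ norm defined by the symmetrizer. Fix $M$ with $(M+1)\beta>C_*$. Gronwall's inequality and a continuity argument give $t_1<0$, independent of $T$, such that $z$ exists on $[-T,t_1]$ and
\[
\|w(t)\|_{H^\ell}\le Ce^{(M+1)\beta t}.
\]
By uniqueness, $z$ is invariant under rotation by $2\pi/n$. Letting $T\to\infty$ along a subsequence, the Arzel\`a--Ascoli theorem gives a classical solution on $(-\infty,t_1]$ with the same symmetry and the same bound.

\textbf{Step 5. The vorticity.} The potential vorticity of this solution is transported, and it converges uniformly to $Q\ge0$ as $t\to-\infty$. So it is nonnegative. Moreover,
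\[
z=2\Re(e^{-i\omega t}z_{10})+O(e^{2\beta t})\quad\text{in }H^\ell .
\]
By Step 2, the vorticity $\varpi$ at a sufficiently negative time differs from $\zeta$. It is not another translate of $\zeta$ either, because $\varpi$ is invariant under rotation by $2\pi/n$ and $n\ge2$. The continuous function $x_0\mapsto\|\varpi-\zeta(\cdot-x_0)\|_{L^2}$ is thus positive, and it has a positive limit at infinity. Hence its infimum is positive. A shift in time completes the proof.
\end{proof}

\subsection{Density of unstable vortices}

\begin{lemma}\label{L:persist}
Suppose that the vortex with vorticity $\zeta$ has a growing mode $(m,\omega)$. Let $\zeta_k\ge0$ be bounded, supported in $[0,R]$ and equal to $\zeta$ in a fixed neighborhood of $0$. Assume that $\zeta_k\to\zeta$ in $L^2$. Then for large $k$ the vortex with vorticity $\zeta_k$ and the same $\ve$ has a growing mode $(m,\omega_k)$, with $\omega_k\to\omega$.
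\end{lemma}

\begin{proof}
The functions $\Omega_k$, $r\Omega_k^2$ and $c_k^2$ converge uniformly. In particular, there is no vacuum for large $k$. In \eqref{A} we have
\[
\frac{c^2}{\rho}\dv(\rho\bu)=c^2\dv\bu+r\Omega^2u,
\]
and the graph norm on $D_m$ bounds $u$ uniformly on compact subsets of $(0,\infty)$. Hence the linearized operators converge in norm as maps from $D_m$ to $\mathcal H_m$. By Lemma \ref{L:fredholm}, $\omega$ is an isolated eigenvalue. The Riesz projections on any small circle around it therefore converge in norm.
\end{proof}

\begin{corollary}\label{C:dense}
Nonlinear orbital instability in the sense of Theorem \ref{T:nonlinear} holds for the following vortices with vorticity in $C_0^\infty(\R^2)$.
\begin{enumerate}
\item[(i)] All sufficiently close smoothings, in the sense of Lemma \ref{L:persist}, of any patch or any Rankine vortex.
\item[(ii)] Any vortex with nonincreasing vorticity that has a Kelvin wave, for all sufficiently small $\ve>0$.
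\item[(iii)] For each fixed $\ve$, a set of vortices with nonincreasing vorticity that is dense, in the $L^\infty$ norm of $\zeta$, among subsonic vortices with continuous nonincreasing vorticity.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorems \ref{T:patch} and \ref{T:rankine}, Lemma \ref{L:persist} and Theorem \ref{T:nonlinear}. Part (ii) follows from Theorems \ref{T:low} and \ref{T:nonlinear}.

For (iii), approximate the given vorticity uniformly by a smooth nonincreasing $\zeta_1$ supported in $[0,R)$, enlarging $R$ if necessary. For a close approximation and small $\delta>0$, the vortex with vorticity $\zeta_1+\delta\mathbf 1_{[0,R)}$ is subsonic. By Theorem \ref{T:edge} it has a growing mode with $m\ge2$. Replace $\mathbf 1_{[0,R)}$ by a smooth nonincreasing cutoff that differs from it only in a thin layer at $R$. Then apply Lemma \ref{L:persist} and Theorem \ref{T:nonlinear}.
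\end{proof}

\section{Extensions and future problems}

The solutions of Theorem \ref{T:nonlinear} also solve the full Euler equations with constant entropy. They also solve the equations on $\R^2\times\mathbf T$ as columnar flows. So the instability carries over to both settings.

Three questions are not settled here. The first concerns smooth vortices without Kelvin waves. Damping at the critical layer is expected to dominate for them at small Mach number \cite{SM}. By Corollary \ref{C:dense}(iii), a stability theorem for such vortices would need hypotheses that are not open in $L^\infty$.

The second is the nonlinear instability of the discontinuous vortices themselves. Our argument gives it only for their smoothings.

The third is the effect of the Coriolis force, which is included in \cite{Ford}. It opens a gap in the continuous spectrum, and real eigenvalues of negative energy in this gap would have to be counted.

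\section{Appendix}

\subsection*{Appendix 1}

We prove Lemma \ref{L:largem}. By continuity it suffices to obtain a uniform estimate for $\Im s>0$. Then the Jost solution $y$ of \eqref{ext} decays exponentially.

For $r\ge R$ we have $\sigma=m\nu+s$, where $\nu=\Omega(R)(1-R^2/r^2)$. With $x=R^2/r^2$, the function $\nu^2/c^2$ is a positive multiple of $(1-x)^2/(1-\kappa x)$. So it increases with $r$. Write $P=P_1+iP_2$. For large $m$,
\[
|P_1|\le Cm^2,\qquad P_1'\le-\frac{2m^2}{r^3}+\frac{Cm}{r^3}\le-\frac{m^2}{r^3},\qquad P_2=-\frac{2\Re\sigma\,\Im s}{c^2}.
\]
Fix $R<R_1<R_2$ such that $\alpha^2:=r^{-2}-\nu^2/c^2>0$ on $[R,R_2]$, and take $\alpha>0$.

\textbf{Step 1. A bound beyond $R_1$.} On $[R_1,\infty)$, the function $-P_2$ is comparable to $\mu=m\Im s\le Cm$. Put $N_1=|y(R_1)|^2+|y'(R_1)|^2$. In this step, integrals are over $(R_1,\infty)$ with respect to $dr$. Multiply \eqref{ext} by $\bar y$ and take the imaginary part and then the real part. This gives
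\[
\mu\int|y|^2\le CN_1,\qquad\mu\int|y'|^2\le Cm^2N_1 .
\]
Next, integrate the identity
\[
\big(|y'|^2-P_1|y|^2\big)'=-P_1'|y|^2+2P_2\Im(y'\bar y).
\]
The two previous bounds yield $\int r^{-3}|y|^2\le CN_1$. Using \eqref{ext} and interpolation to estimate $y'$, we obtain
\begin{equation}\label{poly}
\int_{R_1}^{R_2}\big(|y|^2+|y'|^2\big)\,dr\le Cm^4N_1 .
\end{equation}

\textbf{Step 2. Exclusion of the growing solution.} On $[R,R_2]$ we have $P=m^2\alpha^2+O(m)$. Hence $y_\pm=\alpha y\pm y'/m$ satisfy
\[
y_\pm'=\pm m\alpha y_\pm+O(|y_+|+|y_-|).
\]
The ratio $\vartheta=|y_-|/|y_+|$ obeys $\vartheta'\le-2m\alpha\vartheta+C(1+\vartheta)^2$. Fix a large constant $K$ and let $m\ge K$.

Suppose that $\vartheta(R)\le m/K$. Then this bound persists on $[R,R_2]$, and $|y_+|'\ge m|y_+|/C$ there. It follows that $N_1\le Cm^4|y_+(R_1)|^2$, while
\[
|y_+(r)|\ge e^{m(r-R_1)/C}|y_+(R_1)|\qquad(R_1\le r\le R_2).
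\]
For large $m$ this contradicts \eqref{poly}.

Therefore $|y_+(R)|\le Km^{-1}|y_-(R)|$. Since $\alpha(R)=1/R$, we conclude that $y(R)\ne0$ and $Ry'(R)/y(R)=-m+O(1)$. This quantity differs from $Z$ by a constant, which proves the lemma.

\subsection*{Appendix 2}

We prove Lemma \ref{L:hankel}. For $r\ge R$, the function $\psi=\sqrt\rho\,\phi$ solves
\[
\psi''+\frac{\psi'}{r}+\Big(k^2-\frac{m^2}{r^2}\Big)\psi=V\psi,\qquad V=k^2-\frac{\sigma^2}{c^2}+\frac{\Delta\sqrt\rho}{\sqrt\rho}=O\Big(\frac{\ve^2}{r^2}\Big).
\]
Let $\mathcal J$ be the Bessel function of order $m$. Up to a constant factor, the Jost solution is the solution of
\[
\psi(r)=H(kr)+\int_r^\infty\Gamma(r,\tau)V(\tau)\psi(\tau)\,\tau\,d\tau,
\]
where
\[
\Gamma(r,\tau)=\frac\pi{2i}\big(\mathcal J(kr)H(k\tau)-H(kr)\mathcal J(k\tau)\big).
\]
For $x\ne0$ in the closed first quadrant, $H(x)$ does not vanish, and $|H(x)|$ is comparable to $(|x|^{-m}+|x|^{-1/2})e^{-\Im x}$. Moreover \cite{Olver},
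\[
|xH'|\le C(1+|x|)|H|,\qquad(1+|x|)|\mathcal J|+|x\mathcal J'|\le C|H|^{-1}.
\]
In particular, $(1+|k|\tau)|H(k\tau)|^2\le C(1+|k|r)|H(kr)|^2$ for $\tau\ge r$. Consequently
\[
\Big(|\Gamma(r,\tau)|+\frac{|r\partial_r\Gamma(r,\tau)|}{1+|k|r}\Big)\Big|\frac{H(k\tau)}{H(kr)}\Big|\le\frac C{1+\ve\tau}.
\]
Since
\[
\int_R^\infty\frac{|V|\tau}{1+\ve\tau}\,d\tau=O(\ve^2|\log\ve|),
\]
iteration gives $\psi/H(kr)=1+o(1)$ uniformly on $[R,\infty)$. Differentiating the integral equation gives $r\psi'=krH'(kr)+o(1)|H(kr)|$ for $r\le1/\ve$. Finally $\rho-1$ and $r\rho'$ are $O(\ve^2)$, so the same estimates hold for $\phi_+$. The limit of $Z$ follows because $xH'(x)/H(x)\to-m$ as $x\to0$.

\begin{thebibliography}{99}

\bibitem{Arnold} Arnold, V. I., \textit{Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid}, Dokl. Akad. Nauk SSSR \textbf{162} (1965), 975--978.

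\bibitem{BM} Broadbent, E. G. and Moore, D. W., \textit{Acoustic destabilization of vortices}, Phil. Trans. R. Soc. Lond. A \textbf{290} (1979), 353--371.

\bibitem{Ford} Ford, R., \textit{The instability of an axisymmetric vortex with monotonic potential vorticity in rotating shallow water}, J. Fluid Mech. \textbf{280} (1994), 303--334.

\bibitem{Friedman} Friedman, J. L., \textit{Ergosphere instability}, Comm. Math. Phys. \textbf{63} (1978), 243--255.

\bibitem{GS} Gallay, T. and \v{S}ver\'ak, V., \textit{Arnold's variational principle and its application to the stability of planar vortices}, Anal. PDE \textbf{17} (2024), 681--722.

\bibitem{Grenier} Grenier, E., \textit{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. \textbf{53} (2000), 1067--1091.

\bibitem{GSS} Grillakis, M., Shatah, J. and Strauss, W., \textit{Stability theory of solitary waves in the presence of symmetry. II}, J. Funct. Anal. \textbf{94} (1990), 308--348.

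\bibitem{KL} Kop'ev, V. F. and Leont'ev, E. A., \textit{Acoustic instability of an axial vortex}, Sov. Phys. Acoust. \textbf{29} (1983), 111--115.

\bibitem{LWZ} Lin, Z., Wang, Z. and Zeng, C., \textit{Stability of traveling waves of nonlinear Schr\"odinger equation with nonzero condition at infinity}, Arch. Ration. Mech. Anal. \textbf{222} (2016), 143--212.

\bibitem{LZ} Lin, Z. and Zeng, C., \textit{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. \textbf{275} (2022), no. 1347; arXiv:1703.04016.

\bibitem{Majda} Majda, A., \textit{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, New York, 1984.

\bibitem{MP} Marchioro, C. and Pulvirenti, M., \textit{Some considerations on the nonlinear stability of stationary planar Euler flows}, Comm. Math. Phys. \textbf{100} (1985), 343--354.

\bibitem{Moschidis} Moschidis, G., \textit{A proof of Friedman's ergosphere instability for scalar waves}, Comm. Math. Phys. \textbf{358} (2018), 437--520; arXiv:1608.02035.

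\bibitem{Olver} Olver, F. W. J., \textit{Asymptotics and special functions}, Academic Press, New York, 1974.

\bibitem{Pontryagin} Pontryagin, L. S., \textit{Hermitian operators in spaces with indefinite metric}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{8} (1944), 243--280.

\bibitem{Ripa} Ripa, P., \textit{General stability conditions for zonal flows in a one-layer model on the $\beta$-plane or the sphere}, J. Fluid Mech. \textbf{126} (1983), 463--489.

\bibitem{SM} Schecter, D. A. and Montgomery, M. T., \textit{Damping and pumping of a vortex Rossby wave in a monotonic cyclone: critical layer stirring versus inertia--buoyancy wave emission}, Phys. Fluids \textbf{16} (2004), 1334--1348.

\bibitem{Sozou} Sozou, C., \textit{New solutions representing adiabatic transverse waves in a Rankine vortex}, Proc. R. Soc. Lond. A \textbf{413} (1987), 225--234.

\bibitem{Kelvin} Thomson, W. (Lord Kelvin), \textit{Vibrations of a columnar vortex}, Phil. Mag. \textbf{10} (1880), 155--168.

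\bibitem{Vishik} Vishik, M., \textit{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I, II}, arXiv:1805.09426, arXiv:1805.09440.

\end{thebibliography}

\end{document}
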